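\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{qthm}{Theorem}
\newtheorem*{mainthm}{Theorem \ref{main}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\tr}{\operatorname{tr}}

\title{Separability in word-hyperbolic groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct infinite word-hyperbolic groups with Kazhdan's property (T) in which every quasi-convex subgroup is separable. In particular a word-hyperbolic group may engulf all of its proper quasi-convex subgroups without being virtually special.
\end{abstract}

\section{Introduction}

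A subgroup is \emph{separable} when the finite index subgroups containing it have no other elements in common, and \emph{engulfed} when at least one of them is proper. A word-hyperbolic group is called \emph{QCERF} if all of its quasi-convex subgroups are separable. Long \cite{Long} discovered that for closed hyperbolic 3-manifold groups the weak condition, imposed on enough subgroups, very nearly implies the strong one. Niblo and Williams \cite{NW} carried his argument over to word-hyperbolic groups, and Minasyan \cite{Min1} gave it the following form.

\begin{qthm}[Niblo, Williams; Minasyan]
A residually finite word-hyperbolic group which engulfs each of its proper quasi-convex subgroups is QCERF.
\end{qthm}

This leaves the problem of deciding which groups satisfy the hypothesis. By \cite{KW} and \cite{AGM}, all word-hyperbolic groups would do so if every non-trivial one had a proper subgroup of finite index. That possibility has recently been ruled out: OpenAI \cite{OAI} constructed a word-hyperbolic group which is not residually finite, and Sandhu and Thom \cite{ST} one which is not sofic. On the positive side there is the following theorem \cite{HW,Agol}.

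\begin{qthm}[Haglund, Wise; Agol]
A word-hyperbolic group which acts properly and cocompactly on a CAT(0) cube complex is virtually special, and is therefore QCERF.
\end{qthm}

As far as we know this covers every word-hyperbolic group previously shown to be QCERF, so it is natural to ask whether the converse holds. The extreme test case is that of infinite groups with Kazhdan's property (T), since these have a fixed point in every action on a CAT(0) cube complex \cite{NR}. The closest earlier results point in both directions:

\begin{itemize}
\item Lackenby, Long and Reid \cite{LLR} showed that the fundamental group of a closed orientable hyperbolic 3-manifold which engulfs its geometrically finite subgroups of infinite index cannot have even the weaker property $(\tau)$.
\item Ershov and Jaikin-Zapirain \cite{EJ2} constructed infinite Kazhdan groups in which every finitely generated subgroup is separable. These are torsion groups.
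\item Some word-hyperbolic Kazhdan groups have many finite quotients. Cocompact lattices in $\mathrm{Sp}(n,1)$ are residually finite. Caprace, Conder, Kaluba and Witzel \cite{CCKW} found triangles of finite groups with finite simple quotients of arbitrarily large rank, and Caprace and Kassabov \cite{CK} found examples with large alternating quotients. These results do not separate general quasi-convex subgroups.
\end{itemize}

We show that the converse fails in the extreme case.

\begin{mainthm}
For every sufficiently large prime $p$ there is an infinite word-hyperbolic group $G$ with property (T) in which every quasi-convex subgroup is separable. The group $G$ is generated by elements of order $p$, and acts properly and cocompactly on a two dimensional CAT($-1$) complex.
\end{mainthm}

Thus engulfing does not force a word-hyperbolic group to have a virtual splitting, or positive virtual first Betti number, or to fail property $(\tau)$.

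Our model is Hall's proof \cite{Hall} for free groups, in which a finite piece of the coset space $G/H$ is completed to a finite $G$-set. The canonical completion of \cite{HW} does the same for special groups. We take $G$ to be a triangle of finite groups, as in \cite{LMW,CCKW}, and replace the finite piece of $G/H$ by the $\mathbb F_p$-vector space which it spans. We then complete the actions of the three vertex groups in rotation, adding new vectors each time. In characteristic $p$ the edge groups can act on the new vectors with short Jordan blocks, and once this has been arranged the process can be stopped. It takes six rounds, whatever $H$ is, and needs only finitely many kinds of module. We \emph{define} the vertex groups to be the groups which act on these modules.

The hard part is to make those vertex groups expand well enough to give property (T). For this the edge groups are products $A\times B$. While the action of $B$ is being shortened the factor $A$ supplies the expansion, and then the two factors exchange roles. Our estimates use the method of angles of Dymara and Januszkiewicz \cite{DJ} and Ershov and Jaikin-Zapirain \cite{EJ1}. The idea of producing large special linear groups from a few block elementary matrices is Kassabov's \cite{Kas}.

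\section{Word-hyperbolic triangles of groups}

Fix a prime $p\geq5$ and write $k=\mathbb F_p$. Modules will be finite dimensional over $k$, whereas representations will be unitary. A module has \emph{depth at most $\ell$} if it is built from a chain of submodules with $\ell$ successive quotients, on each of which the action is trivial. The group then acts as a $p$-group of class less than $\ell$.

Let $A$ and $B$ be elementary abelian $p$-groups with bases $a_1,\dots,a_4$ and $b_1,\dots,b_4$, and put $U=A\times B$. Let $U^\pm=A^\pm\times B^\pm$ be two copies of $U$, and let $\Phi=U^-*U^+$.

\begin{defn}
A \emph{marked group} is a finite quotient of $\Phi$, together with the quotient map. We say that $K$ \emph{covers} $K'$ if $\Phi\to K'$ factors through $K$. The \emph{join} of $K'$ and $K''$ is the image of $\Phi$ in $K'\times K''$. For a $\Phi$-module $W$ we write $\Gamma(W)$ for the image of $\Phi$ in $\GL(W)$.
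\end{defn}

Let $I$ be the augmentation ideal of $k\Phi$ and put $K^0=\Gamma(k\Phi/I^8)$. This is a $p$-group of class at most $7$, and it covers $\Gamma(W)$ whenever $W$ has depth at most $8$.

\begin{lem}\label{girth}
If $1\leq m\leq7$ and $u_1,\dots,u_m$ are non-trivial elements taken alternately from $U^-$ and $U^+$, then $u_1\cdots u_m\neq1$ in $K^0$.
\end{lem}

\begin{proof}
Take the tensor algebra of the vector space $U^-\oplus U^+$, modulo $U^-\otimes U^-$, $U^+\otimes U^+$ and all tensors of degree $8$. Letting $u\in U^\pm$ act as left multiplication by $1+u$ gives a module of depth at most $8$. The product sends $1$ to an element whose part of degree $m$ is $u_1\otimes\dots\otimes u_m\neq0$.
\end{proof}

Let $K$ be a marked group covering $K^0$, and take copies $U_1,U_2,U_3$ of $U$, with subscripts read modulo $3$. Define $G=G(K)$ to be the quotient of $U_1*U_2*U_3$ obtained by imposing on each pair $(U_i,U_{i+1})$ all the relations satisfied by $(U^-,U^+)$ in $K$. Put $K_i=\langle U_i,U_{i+1}\rangle$.

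By Lemma \ref{girth} this is a triangle of groups with angles at most $\pi/4$, so the theorem of Gersten and Stallings applies (see \cite{Sta} and \cite[II.12]{BH}). Each $K_i$ is isomorphic to $K$, and $G$ acts on an infinite two dimensional CAT($-1$) simplicial complex $X$, without inversions and simply transitively on the triangles. The base triangle $\Delta$ has a vertex of \emph{type} $i$ with stabiliser $K_i$ for each $i$, and its edge with vertices of types $i-1$ and $i$ has stabiliser $U_i$. The complex is flag, and its vertex links are bipartite graphs of girth at least $8$. In particular $G$ is infinite and word-hyperbolic, and $X$ is $7$-systolic.

A full subcomplex $Z\subseteq X$ is \emph{convex} if it contains every shortest edge path between two of its vertices. Write $d(x)$ for the edge path distance from a vertex $x$ to $Z$, and $Z_n$ for the full subcomplex on the vertices with $d\leq n$. We need three facts. The first is due to Haglund and \'Swi\k{a}tkowski \cite{HS}, and the others to Januszkiewicz and \'Swi\k{a}tkowski \cite[Section 7]{JS}.

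\begin{itemize}
\item[(C1)] Every quasi-convex subgroup of $G$ acts cocompactly on some non-empty convex subcomplex $Z$.
\item[(C2)] If $Z$ is convex then so is every $Z_n$.
\item[(C3)] If $Z$ is convex and $d(x)=n\geq1$, then the neighbours of $x$ with $d=n-1$ span a simplex $\pi(x)$, and every neighbour of $x$ with $d=n$ is adjacent to a vertex of $\pi(x)$.
\end{itemize}

The next lemma is the only other geometric input.

\begin{lem}\label{core}
Let $H<G$ be torsion free and quasi-convex. Every finite subset of $Y=G/H$ lies in a finite $K_1$-invariant set $Y_1\subseteq Y$ such that no $U_1$-orbit contains two points of $K_2Y_1\setminus Y_1$.
\end{lem}

\begin{proof}
Identify $gH$ with the $H$-orbit of the triangle $g^{-1}\Delta$. Choose $Z$ as in (C1), let $\Sigma$ be the set of vertices of type $1$ in $Z_n$, and let $Y_1$ consist of the orbits of triangles having a vertex in $\Sigma$. This set is finite and $K_1$-invariant, and it contains the given subset if $n\geq1$ is large. The set $K_2Y_1$ consists of the orbits of triangles whose vertex of type $2$ is adjacent to $\Sigma$.

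If the conclusion fails, there are distinct triangles $vwz$ and $vwz'$, with $v\notin\Sigma$ of type $1$ and $w$ of type $3$, such that $z$ and $z'$ are adjacent to vertices $\sigma$ and $\sigma'$ of $\Sigma$. The vertices $z,z'$ lie in $Z_{n+1}$ and are not adjacent, so $d(v)=n+1$ by (C2). By (C3) each of them lies in $\pi(v)$ or is adjacent to a vertex of $\pi(v)$, and at most one of them lies in $\pi(v)$. Hence $\pi(v)$ has a vertex of type $3$ adjacent to both. The link of $v$ has no $4$-cycles, so this vertex is $w$, and $d(w)=n$.

If $d(z)=n+1$ then $\sigma$ and $w$ both lie in $\pi(z)$, so $\sigma$ is in the link of $w$. The same holds for $z'$ and $\sigma'$. Therefore some subpath of $\sigma,z,v,z',\sigma'$ passing through $v$ lies in the link of $w$, has its ends in $Z_n$, and has its interior vertices outside $Z_n$. By (C3) applied to $w$, its ends are joined inside $Z_n$ by a path of length at most $3$ in that link. This gives a cycle of length at most $7$ in the link, which is a contradiction.
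\end{proof}

\section{Angles}

Let $L$ be a finite group generated by subgroups $L_1$ and $L_2$. Define $\cos(L_1,L_2)$ to be the supremum of $|\langle v,w\rangle|$ over unit vectors $v$ fixed by $L_1$ and $w$ fixed by $L_2$ in non-trivial irreducible representations of $L$. It is $0$ if there are no such vectors. Writing $E_L$ for the projection onto the vectors fixed by $L$, in every representation we have
\[
\|E_{L_1}E_{L_2}-E_L\|\leq\cos(L_1,L_2).
\]
For a marked group $K$ we write $\cos K$ for the cosine between the images of $U^-$ and $U^+$.

The next two lemmas are versions of known estimates; see \cite{EJK,CK} and \cite{DJ,EJ1} respectively. We include the short proofs. Put $\varepsilon_1=0$ and $\varepsilon_{j+1}=(\varepsilon_j+1/p)^{1/2}$. This sequence is increasing, and each term tends to $0$ as $p\to\infty$. \emph{From now on $p$ is so large that $\varepsilon=\varepsilon_{10}\leq1/320$.}

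\begin{lem}\label{nil}
If $L$ is a $p$-group of class at most $j$ then $\cos(L_1,L_2)\leq\varepsilon_j$.
\end{lem}

\begin{proof}
Let $v,w$ be as in the definition, in a representation $\rho$. Then $\rho$ is not one dimensional, which settles the case $j=1$ and shows in general that $\dim\rho\geq p$. The centre of $L$ acts trivially on $\rho\otimes\bar\rho$. The invariant vectors there form a line, along which $v\otimes\bar v$ and $w\otimes\bar w$ have components of length $(\dim\rho)^{-1/2}$. By induction
$|\langle v,w\rangle|^2=\langle v\otimes\bar v,w\otimes\bar w\rangle\leq1/p+\varepsilon_{j-1}$.
\end{proof}

\begin{lem}\label{gap}
Let a group be generated by finite subgroups $L_1,\dots,L_m$, each of which commutes with all but at most $r$ of the others. Suppose that each pair generates a finite group and has cosine at most $\eta$. Then $\sum_i(1-E_{L_i})\geq1-r\eta$ in every representation without invariant vectors. In particular the group has property (T) if $r\eta<1$.
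\end{lem}

\begin{proof}
Put $q_i=1-E_{L_i}$ and $q=\sum q_i$. The spectrum of $q_i+q_j$ lies in $\{0\}\cup[1-\eta,2]$. Hence $(q_i+q_j)^2\geq(1-\eta)(q_i+q_j)$, that is, $q_iq_j+q_jq_i\geq-\eta(q_i+q_j)$. For commuting pairs the left hand side is non-negative. Summing gives $q^2\geq(1-r\eta)q$, and the kernel of $q$ is the space of invariant vectors.
\end{proof}

\begin{cor}\label{four}
Let $L^\pm$ be abelian subgroups of a finite group, with $L^\pm$ generated by subgroups $L_1^\pm,\dots,L_4^\pm$. If every $\langle L^-_s,L^+_t\rangle$ is a $p$-group of class at most $10$, then $\cos(L^-,L^+)\leq1/10$.
\end{cor}

\begin{proof}
Work in a representation of $\langle L^-,L^+\rangle$ without invariant vectors. By Lemma \ref{nil} we have $\|[E_{L_s^-},E_{L_t^+}]\|\leq2\varepsilon$. Since $E_{L^-}$ is the product of the $E_{L_s^-}$, it follows that $\|[E_{L^-},E_{L_t^+}]\|\leq8\varepsilon$. So $T=E_{L^-}E_{L^+}$ satisfies $(1-E_{L_s^-})T=0$ and $\|(1-E_{L_t^+})T\|\leq8\varepsilon$. Lemma \ref{gap} with $r=4$ now gives $(1-4\varepsilon)\|T\|^2\leq4(8\varepsilon)^2$, and so $\|T\|\leq32\varepsilon$.
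\end{proof}

Joins can have much larger cosine than their factors. A standard trick with square roots of positive operators shows that this does not happen when the factors have very different sizes.

\begin{lem}\label{join}
Let $K$ be the join of marked groups $K'$ and $K''$. Suppose that $Q\lhd K''$, that $K'$ covers $K''/Q$, and that every representation of $K''$ which is non-trivial on $Q$ has dimension at least $m$. Then
\[
\cos K\leq\max\bigl\{\cos K',\ (\cos K''+|K'|/m)^{1/2}\bigr\}.
\]
\end{lem}

\begin{proof}
Each non-trivial irreducible representation of $K$ occurs in the restriction of an irreducible representation $\sigma\otimes\tau$ of $K'\times K''$. If $\tau$ is trivial on $Q$ then this restriction factors through $K'$, and the first bound applies.

Otherwise $\dim\tau\geq m$. Regard unit vectors of $\sigma\otimes\tau$ fixed by $U^-$ and $U^+$ as operators $T_-,T_+\colon\sigma^*\to\tau$ of Hilbert--Schmidt norm $1$. Write $T_\pm=\rho_\pm V_\pm$, where $\rho_\pm=(T_\pm T_\pm^*)^{1/2}$ and $\|V_\pm\|\leq1$. Then $\rho_\pm$ is a unit vector of $\tau\otimes\bar\tau$ fixed by $U^\pm$. As an operator it has rank at most $|K'|$, so its component along the invariant line has length at most $(|K'|/m)^{1/2}$. Hence $\tr(\rho_+\rho_-)\leq\cos K''+|K'|/m$. Finally H\"older's inequality for Schatten norms gives
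\[
|\tr(T_+^*T_-)|=\bigl|\tr\bigl(\rho_+^{1/2}\rho_-^{1/2}\cdot\rho_-^{1/2}V_-V_+^*\rho_+^{1/2}\bigr)\bigr|
\leq\|\rho_+^{1/2}\rho_-^{1/2}\|_2\,\|\rho_-^{1/2}\|_4\,\|\rho_+^{1/2}\|_4,
\]
and the right hand side equals $\tr(\rho_+\rho_-)^{1/2}$.
\end{proof}

\section{Separability}

Modules for $G(K)$ will be assembled in the following pattern.

\begin{lem}\label{ladder}
Let $D_t$, $t\in\mathbb Z$, be finite dimensional vector spaces, almost all zero. Suppose that for each $t$ we are given linear actions of $U_t$ on $D_t$ and on $D_{t-2}\oplus D_{t-1}$. Then
\[
W_t=D_{t-2}\oplus D_{t-1}\oplus D_t
\]
is a $\Phi$-module, with $U^-=U_t$ and $U^+=U_{t+1}$. If $K$ covers every $\Gamma(W_t)$, then these actions make $M=\bigoplus D_t$ a $G(K)$-module.
\end{lem}

\begin{proof}
The group $U_{t+1}=U_{t-2}$ acts on $D_{t-2}$ and on $D_{t-1}\oplus D_t$, so it acts on $W_t$. For each $i$ the space $M$ is the direct sum of the $W_t$ with $t\equiv i$ modulo $3$. This defines the action of $U_i$ on $M$, and shows that the relations between $U_i$ and $U_{i+1}$ hold.
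\end{proof}

We now describe the step which produces $D_t$ from the earlier spaces. A \emph{based module} is a module $\Pi$ with a basis, one element $e$ of which is distinguished. Let $\Pi^0$ be the span of the other basis elements. For a vector space $D$ we let the group act on $\Pi\otimes D$ through the first factor, and we identify $D$ with $e\otimes D$.

We use four based $U$-modules.
\begin{itemize}
\item The trivial module $k$.
\item The regular module $k[U]$, with $e=1$.
\item The module $J$ with basis $j_0,j_1,j_2$ and $e=j_1$. Here $b_4-1$ acts by $j_0\mapsto j_1\mapsto j_2\mapsto0$, and the other seven generators of $U$ act trivially.
\item The module $\tilde J=k[A]\otimes J$, with $e=1\otimes j_1$.
\end{itemize}
When $k[A]$ is regarded as a $U$-module, $B$ acts trivially.

\begin{defn}
A \emph{datum} $(\Pi,D,F)$ consists of a based $U$-module $\Pi$ and two $U$-modules $D$ and $F$. Put
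\[
P=(\Pi\otimes D)\oplus F,\qquad D'=(\Pi^0\otimes D)\oplus F,
\]
so that $P=D\oplus D'$ as a vector space. Let $U^-$ act on $P$ through $\Pi$ and $F$, and let $U^+$ act on $D$ by its given module structure.

Let $\Pi'$ be another based $U$-module. A \emph{completion of the datum towards $\Pi'$} is a $\Phi$-module $W$ with the following two properties.
\begin{itemize}
\item[(i)] As a $U^+$-module, $W=D\oplus(\Pi'\otimes D')\oplus F'$ for some $U$-module $F'$. Thus as a vector space $W=P\oplus D''$, where $D''=(\Pi'^0\otimes D')\oplus F'$.
\item[(ii)] The group $U^-$ acts on $P$ as prescribed, and leaves $D''$ invariant.
\end{itemize}
The $U^-$-module $D''$ and the $U^+$-module $F'$ are the \emph{outputs}. The \emph{plain} completion is the one with $F'=0$ and with $U^-$ acting trivially on $D''$.
\end{defn}

Data with the same $\Pi$ can be added. A direct sum of completions towards $\Pi'$ is a completion of the sum of the data, and the outputs add.

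\begin{defn}\label{kit}
A \emph{kit} is a list of seven completions:
\begin{itemize}
\item[(a)] completions towards $\tilde J$ of the four data
\[
(k[U],k[U],0),\quad(k[U],0,k[U]),\quad(\tilde J,k[U],0),\quad(\tilde J,0,k[A]),
\]
whose outputs are direct sums of copies of $k[A]$;
\item[(b)] completions towards $J$ of the three data
\[
(\tilde J,k[A],0),\quad(\tilde J,0,k[A]),\quad(J,k[A],0),
\]
whose outputs have depth at most $3$.
\end{itemize}
\end{defn}

\begin{thm}\label{sep}
Suppose that the marked group $K$ covers $K^0$, and covers $\Gamma(W)$ for every member $W$ of some kit. Then every quasi-convex subgroup of $G=G(K)$ is separable.
\end{thm}

\begin{proof}
First let $H$ be quasi-convex and torsion free, and let $g\notin H$. Write $g$, and each member of a finite generating set of $H$, as a word in $U_1\cup U_2\cup U_3$. Apply these words one letter at a time to the base point $y_0$ of $Y=G/H$, and choose $Y_1$ as in Lemma \ref{core} containing all the points visited. Put $Y_2=K_2Y_1$ and $Y_3=K_3Y_2$, and define
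\[
D_1=k[Y_1],\qquad D_2=k[Y_2\setminus Y_1],\qquad D_3=k[Y_3\setminus Y_2],
\]
with $D_t=0$ for $t\leq0$. The action on $Y$ supplies the actions required by Lemma \ref{ladder} for $t\leq3$, and $W_t=k[Y_t]$ is a $K$-module for $t=1,2,3$. It also supplies an action of $U_4=U_1$ on $D_2\oplus D_3=k[Y_3\setminus Y_1]$.

Finite subgroups act freely on $Y$, because $H$ is torsion free. So $D_2$ is a free $U_2$-module and $D_3$ is a free $U_3$-module. By the choice of $Y_1$, the map $u\otimes y\mapsto uy$ gives an isomorphism of $U_4$-modules
\[
D_2\oplus D_3\cong(k[U]\otimes D_2)\oplus F_4 ,
\]
where $F_4$ is spanned by the $U_1$-orbits in $Y_3$ which miss $Y_2$. The module $F_4$ is free, and $D_3$ corresponds to $(k[U]^0\otimes D_2)\oplus F_4$.

We now proceed by induction on $t\geq4$. At the start of round $t$, the action of $U^-=U_t$ on $D_{t-2}\oplus D_{t-1}$ and the action of $U^+=U_{t-2}$ on $D_{t-2}$ form a datum $(\Pi_t,D_{t-2},F_t)$ with $D'=D_{t-1}$. We choose a completion $W_t$ towards some $\Pi_{t+1}$, and call its outputs $D_t$ and $F_{t+1}$. This defines the action of $U_t$ on $D_t$, and the action of $U_{t+1}$ on
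\[
D_{t-1}\oplus D_t=(\Pi_{t+1}\otimes D_{t-1})\oplus F_{t+1}.
\]
This formula uses only the vector space structure of $D_{t-1}$. So, together with the action of $U_{t-1}$ on $D_{t-1}$ which we already have, it forms the datum for round $t+1$.

The rounds run as in the table below. In the columns for $D_{t-2}$ and $F_t$, an entry $k[U]$ or $k[A]$ stands for a direct sum of copies of that module, and ``short'' means of depth at most $3$.
\[
\begin{array}{c|ccc|c}
t&\Pi_t&D_{t-2}&F_t&\Pi_{t+1}\\ \hline
4&k[U]&k[U]&k[U]&\tilde J\\
5&\tilde J&k[U]&k[A]&\tilde J\\
6&\tilde J&k[A]&k[A]&J\\
7&J&k[A]&\text{short}&J\\
8&J&\text{short}&\text{short}&k\\
9&k&\text{short}&0&k
\end{array}
\]

In rounds $4$ and $5$ the datum is a direct sum of data from Definition \ref{kit}(a), and we take the corresponding sum of members of the kit. Thus $D_4,F_5,D_5$ and $F_6$ are sums of copies of $k[A]$. In round $6$ we do the same using Definition \ref{kit}(b), so $D_6$ and $F_7$ are short.

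In round $7$ we use the kit for $(J,D_5,0)$, and the plain completion for $(J,0,F_7)$. The latter is $J\otimes F_7$, with $U^+$ acting through $J$ and $U^-$ acting only on the middle summand $j_1\otimes F_7$. It therefore has depth at most $5$. The outputs $D_7$ and $F_8$ are short.

In round $8$ we take the plain completion towards $k$, so that $D_8=F_9=0$. Here $W_8=(J\otimes D_6)\oplus F_8$, with $U^+$ acting only on $j_1\otimes D_6$, and again the depth is at most $5$. In round $9$ the plain completion is $W_9=D_7$, with $U^-$ acting trivially, and $D_9=0$. We put $D_t=0$ for $t>9$.

Every $W_t$ is a direct sum of $K$-modules, so by Lemma \ref{ladder} the finite vector space $M=\bigoplus D_t$ is a $G$-module. Each $U_i$ acts on the basis $Y_1$ of $D_1$ just as it does in $Y$. Hence $H$ fixes the vector $y_0\in M$ and $g$ does not. The stabiliser of $y_0$ is a finite index subgroup containing $H$ but not $g$.

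Taking $H=1$ shows that $G$ is residually finite. It has only finitely many conjugacy classes of torsion elements, so it has a torsion free subgroup $G_0$ of finite index. If now $H$ is any quasi-convex subgroup, then $H\cap G_0$ is quasi-convex and torsion free, and so is closed in the profinite topology. Then $H$ is closed too, being a finite union of cosets of $H\cap G_0$.
\end{proof}

\section{Completions with small cosine}

It remains to find a kit compatible with property (T). For a $k$-algebra $R$ let $e_{ij}(r)\in\GL_4(R)$ denote the usual elementary matrix. We use the following observation.

\begin{itemize}
\item[($*$)] If $L\leq\GL_4(R)$ contains $e_{12}(1),e_{23}(1),e_{34}(1)$ and $e_{41}(1)$, then $\{r: e_{ij}(r)\in L\}$ is a subalgebra of $R$ which does not depend on $(i,j)$.
\end{itemize}
Indeed these four matrices generate $\SL_4(k)$, whose signed permutation matrices move any position $(i,j)$ to any other, and $[e_{12}(r),e_{23}(r')]=e_{13}(rr')$.

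Choose matrices $\theta^-,\theta^+$ which generate the algebra $M_n(k)$, for instance a cyclic permutation matrix and a diagonal matrix unit. By ($*$) the six block matrices
\[
\begin{aligned}
\tau_1^-&=e_{12}(1),&\quad\tau_2^-&=e_{34}(1),&\quad\tau_3^-&=e_{12}(\theta^-),\\
\tau_1^+&=e_{23}(1),&\tau_2^+&=e_{41}(1),&\tau_3^+&=e_{23}(\theta^+)
\end{aligned}
\]
generate $\SL_{4n}(k)$.

In the first construction $A$ acts freely and supplies the expansion.

\begin{prop}\label{first}
Consider one of the data in Definition \ref{kit}(a). For all large $n$ it has a completion $W$ towards $\tilde J$, with outputs which are sums of copies of $k[A]$, such that $\cos\Gamma(W)\leq1/10$. Moreover $\Gamma(W)$ has a normal subgroup $Q$ which is a direct power of $\SL_{4n}(k)$, and $K^0$ covers $\Gamma(W)/Q$.
\end{prop}

\begin{proof}
\emph{The action of $A^-$ and $A^+$.} Write $A$ additively and let $\Omega=A\times A\times(A\otimes A)\cong k^{24}$. The groups $A^\pm$ act freely on $\Omega$ by
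\[
\alpha^-(x,y,z)=(x+\alpha,\,y,\,z+\alpha\otimes y),\qquad\alpha^+(x,y,z)=(x,\,y+\alpha,\,z),
\]
and they generate a $p$-group $\Lambda$ of class $2$. Let $V=\bigoplus_{\omega\in\Omega}V_\omega$ be the space of functions $\Omega\to k^{4n}$, and let $R$ be the algebra of functions $\Omega\to M_n(k)$. Then $\GL_4(R)$ acts on $V$ pointwise, and it is normalised by the translation action $\lambda$ of $\Lambda$. Put $Q=\SL_{4n}(k)^\Omega\leq\GL_4(R)$.

Take $n\geq20$. Let $\xi^-\in R$ be a diagonal matrix whose non-zero entries are the four coordinates of $y$. Let $\xi^+\in R$ be a diagonal matrix whose non-zero entries are the twenty coordinates of $x$ and $z$. Then $\xi^\pm$ is invariant under $A^\pm$. Put $\tau_4^-=e_{12}(\xi^-)$ and $\tau_4^+=e_{23}(\xi^+)$, and let $a_s^\pm$ act on $V$ as $\lambda(a_s^\pm)\tau_s^\pm$. For each sign the eight factors commute and have order $p$, so this defines actions of $A^-$ and $A^+$. Let $L$ be the group they generate.

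We claim that $L=Q\rtimes\Lambda$. The six generators with $s\leq3$ generate a subgroup of $\Lambda\times\SL_{4n}(k)$ which maps onto the perfect group $\SL_{4n}(k)$. The third term of its lower central series is therefore the group $\SL_{4n}(k)$ of constant matrices. Taking the commutators of $a_4^-$ with $e_{23}(1)$ and of $e_{12}(1)$ with $a_4^+$, we find that $e_{13}(\xi^\pm)\in L$. The coordinates separate the points of $\Omega$, so $M_n(k)$ and $\xi^\pm$ generate $R$. Now ($*$) gives $Q\leq L$, and the claim follows.

Next we check that each $\langle a_s^-,a_t^+\rangle\leq L$ is a $p$-group of class at most $10$. Give the coordinates of $x$ and $y$ weight $1$ and those of $z$ weight $2$. Let $R_d\subseteq R$ consist of the matrices whose entries are polynomials of weighted degree at most $d$, with $R_{-1}=0$. Then $\Lambda$ acts trivially on $R_d/R_{d-1}$. In some order, the positions of $\tau_s^-$ and $\tau_t^+$ are $(h,i)$ and $(i,j)$ with $h,i,j$ distinct. So both generators lie in
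\[
\bigl(e_{hi}(R_2)\,e_{ij}(R_2)\,e_{hj}(R_4)\bigr)\rtimes\Lambda .
\]
This $p$-group has a central series with two steps from $\Lambda$, three from the filtration of $R_2$ and five from that of $R_4$. By Corollary \ref{four}, the cosine between $A^-$ and $A^+$ in $L$ is at most $1/10$.

\emph{Fitting the datum into $V$.} We grade all our spaces by $\Omega$. Call an action \emph{graded} if $A^\pm$ permutes the degrees as it permutes $\Omega$, while $B^\pm$ preserves them. In each of the four data we have
\[
\Pi=k[A]\otimes\Pi_B,\qquad D=k[A]\otimes D_B,\qquad F=k[A]\otimes F_B
\]
for $B$-modules $\Pi_B,D_B,F_B$, with $\Pi_B$ based. Assign degrees as follows, where $d\in D$ and $d'\in D'$ are homogeneous:
\[
\begin{array}{ll}
\alpha\otimes D_B\ \text{ has degree }\alpha^+(0),&\quad\alpha\otimes\Pi_B\otimes d\ \text{ has degree }\alpha^-(\deg d),\\[2pt]
\alpha\otimes F_B\ \text{ has degree }\alpha^-(0),&\quad\alpha\otimes J\otimes d'\ \text{ has degree }\alpha^+(\deg d').
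\end{array}
\]
Then $N=D\oplus(\tilde J\otimes D')$ has a graded $U^+$-action. Its subspace $P$ has a graded $U^-$-action, and the degrees of $P$ lie in the $A^-$-invariant set
\[
\Omega_0=\{(\alpha,\beta,\alpha\otimes\beta):\alpha,\beta\in A\}.
\]

The dimension of $N_\omega$ is constant along $A^+$-orbits. So if $4n\geq\dim N$ we can add a graded $U^+$-module $F'$, with $B^+$ acting trivially, such that $W=N\oplus F'$ has dimension $4n$ in every degree. The complement $D''$ of $P$ is a graded subspace, and its dimension $4n-\dim P_\omega$ in degree $\omega$ is constant along $A^-$-orbits. Choose any graded $A^-$-action on the part of $D''$ lying over $\Omega_0$. Now $A^+$ acts on $W$, and $A^-$ acts on the part of $W$ over $\Omega_0$.

There is an isomorphism of graded spaces $W\to V$ respecting both of these actions. To construct it, choose it arbitrarily in degree $0$ and extend $A^+$-equivariantly to the degrees $(0,\beta,0)$. These represent the distinct $A^-$-orbits in $\Omega_0$, so we can extend $A^-$-equivariantly over $\Omega_0$. The points $(\alpha,\beta,\alpha\otimes\beta)$ with $\alpha\neq0$ lie in $A^+$-orbits which are distinct from one another and from that of $0$, because $(\alpha,\alpha\otimes\beta)$ determines $\beta$. So we can extend $A^+$-equivariantly over these orbits, and then over all the remaining ones.

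Use this isomorphism to define the action of $A^-$ on the whole of $W$. It preserves $D''$, since $D''_\omega=W_\omega$ for $\omega\notin\Omega_0$. Let $B^-$ act trivially on $D''$. Then $W$ is a completion. Its outputs are sums of copies of $k[A]$, because $A^\pm$ acts freely on $\Omega$.

The elements of $B^\pm$ preserve degrees and have order dividing $p$, so they lie in $Q$. Hence $\Gamma(W)=L$. A vector fixed by $U^\pm$ is fixed by $A^\pm$, so $\cos\Gamma(W)\leq1/10$. Finally $\Gamma(W)/Q=\Lambda$ acts faithfully on the affine functions on $\Omega$. These form a module of depth at most $3$, so $K^0$ covers this quotient.
\end{proof}

In the second construction the expansion comes from $B$, which no longer acts freely.

\begin{prop}\label{second}
Consider one of the data in Definition \ref{kit}(b). For all large $n$ it has a completion $W$ towards $J$, with outputs of depth at most $3$, such that $\dim W\geq4n$, $\Gamma(W)=\SL(W)$ and $\cos\Gamma(W)\leq1/10$.
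\end{prop}

\begin{proof}
Write $\beta^\pm=b_4^\pm-1$. In each of the three data, $B^+$ acts trivially on $D$ and $b_1^-,b_2^-,b_3^-$ act trivially on $P$. Moreover on $P$ we have
\begin{equation}\label{inout}
(\beta^-)^3=0,\qquad D\subseteq\beta^-D',\qquad\beta^-\text{ maps $D$ injectively into }D'.
\end{equation}
Put $C_0=j_0\otimes D'$, $C_2=j_2\otimes D'$ and $C=C_0\oplus C_2$. Then $N=D\oplus(J\otimes D')=P\oplus C$. The operator $\beta^+$ kills $D$ and $C_2$, and induces isomorphisms $C_0\to D'\to C_2$.

Take $n\geq\dim C$, and let $F'=S=S_1\oplus\dots\oplus S_4$ with $S_i=k^n$, so that $e_{ij}(r)-1$ maps $S_j$ to $S_i$. Thus $W=N\oplus S$ and $D''=C\oplus S$. Define the remaining actions as follows.
\begin{itemize}
\item For $s\leq3$, the element $b_s^\pm$ acts as $\tau_s^\pm$ on $S$ and trivially on $N$.
\item The groups $A^+$ and $\langle b_4^+\rangle$ act trivially on $S$, and $A^-$ acts trivially on $D''$.
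\item The operator $\beta^-$ maps $S_2$ onto $C$, maps $C$ injectively into $S_1$, and kills $S_1,S_3$ and $S_4$.
\end{itemize}
On $D''$ we have $(b_s^--1)(b_t^--1)=0$ for $s\neq t$, and $(\beta^-)^3=0$. On $S$ we have $(b_s^+-1)(b_t^+-1)=0$ for all $s,t$. So these rules define actions of $U^-$ and $U^+$. They make $W$ a completion, and its outputs have depth at most $3$.

Fix $s$ and $t$, and order the summands of $W$ as
\[
S_4,S_3,S_2,C_0,P,C_2,S_1\quad\text{if }t\neq2,\qquad\qquad S_2,C_0,P,C_2,S_1,S_4,S_3\quad\text{if }t=2.
\]
Both $b_s^--1$ and $b_t^+-1$ map each summand into the sum of the later ones, with the single exception that $\beta^-$ maps $P$ to itself with cube zero. So $W$ has depth at most $9$ as a module for $\langle b_s^-,b_t^+\rangle$. By Corollary \ref{four}, the cosine between $B^-$ and $B^+$ in the group $L\leq\GL(W)$ which they generate is at most $1/10$. As $\Gamma(W)\leq\SL(W)$, it only remains to show that $L=\SL(W)$.

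Certainly $L$ contains $\SL(S)$, acting trivially on $N$. Choose $v_0\in S_3$ and a functional $\varphi_0$ on $W$ which vanishes on the other summands and has $\varphi_0(v_0)=1$. Put $W^0=\ker\varphi_0$. The elements $b_4^\pm$ fix $v_0$ and $\varphi_0$. Hence
\[
T=\{v\in W^0:1+v\otimes\varphi_0\in L\}
\]
is a subspace invariant under $\beta^\pm$. It contains $S\cap W^0$, and in particular $S_2$. So it contains in turn $C=\beta^-S_2$, then $D'=\beta^+C_0$, and then $D$ by \eqref{inout}. Thus $T=W^0$.

Dually, the functionals $\psi$ with $\psi(v_0)=0$ and $1+v_0\otimes\psi\in L$ form a subspace. It is invariant under the transposes of $\beta^\pm$, and contains every functional vanishing on $N\oplus kv_0$. Its annihilator $T'$ in $W^0$ is therefore a subspace of $N$ invariant under $\beta^\pm$. Since $\beta^-$ maps $C$ injectively into $S_1$, we have $T'\subseteq P$. Since $\beta^+$ maps $D'$ injectively into $C_2$, we then have $T'\subseteq D$. Finally \eqref{inout} gives $T'=0$.

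So, in a basis consisting of $v_0$ and a basis of $W^0$, the group $L$ contains all elementary matrices in the row and the column of $v_0$. These generate $\SL(W)$.
\end{proof}

\section{A Kazhdan group with the engulfing property}

\begin{thm}\label{main}
For every sufficiently large prime $p$ there is an infinite word-hyperbolic group $G$ with property (T) in which every quasi-convex subgroup is separable. The group $G$ is generated by elements of order $p$, and acts properly and cocompactly on a two dimensional CAT($-1$) complex.
\end{thm}

\begin{proof}
For $m\geq4$, every non-trivial representation of $\SL_m(k)$ has dimension at least $m-1$. Indeed its kernel is central, so it is faithful on an elementary abelian group of transvections of rank $m-1$. The same bound follows for direct powers of $\SL_m(k)$.

We choose the members $W^1,\dots,W^7$ of a kit one at a time, and let $K^i$ be the join of $K^{i-1}$ and $\Gamma(W^i)$. To obtain $W^i$, apply Proposition \ref{first} or \ref{second} to the $i$th datum, with $n$ so large that $4n-1\geq10|K^{i-1}|$. In the case of Proposition \ref{second} put $Q=\Gamma(W^i)$. In both cases Lemma \ref{join} applies, and gives
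\[
\cos K^i\leq\max\bigl\{\cos K^{i-1},\ (1/10+1/10)^{1/2}\bigr\}.
\]
By Lemma \ref{nil} we have $\cos K^0\leq\varepsilon$. Hence $\cos K^7\leq5^{-1/2}<1/2$.

Let $G=G(K^7)$. By Section 2 it is infinite and word-hyperbolic, and it acts on the complex $X$. It has property (T) by Lemma \ref{gap}, applied to $U_1,U_2,U_3$ with $r=2$. Its quasi-convex subgroups are separable by Theorem \ref{sep}.
\end{proof}

\begin{cor}
There is a compact, locally CAT($-1$), two dimensional complex whose fundamental group $G_0$ is infinite and has the following properties.
\begin{itemize}
\item[\rm(i)] The group $G_0$ engulfs each of its proper quasi-convex subgroups. Every product of finitely many quasi-convex subgroups is closed in its profinite topology.
\item[\rm(ii)] The group $G_0$ has property $(\tau)$. None of its finite index subgroups splits, maps onto $\mathbb Z$, or acts without a fixed point on a CAT(0) cube complex. In particular $G_0$ is not virtually special.
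\end{itemize}
\end{cor}

\begin{proof}
Let $G_0$ be a torsion free subgroup of finite index in $G$. It acts freely on $X$, and it inherits both property (T) and the separability of quasi-convex subgroups. The statement about products is Minasyan's theorem \cite{Min2}, which holds in every QCERF word-hyperbolic group. Part (ii) follows from property (T), using \cite{NR} for cube complexes.
\end{proof}

Note that quasi-convexity enters the argument through Lemma \ref{core}. We do not know whether $G$ engulfs \emph{every} finitely generated subgroup whose limit set is a proper subset of the boundary, which is the stronger hypothesis considered in \cite{NW}. Also, the vertex groups were built to act on a kit, so the proof says nothing about lattices in $\mathrm{Sp}(n,1)$ or about the groups of \cite{CCKW}.

\end{document}
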